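\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\Circle}{\mathbb{S}}
\newcommand{\Diff}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\hu}{\hat u}
\newcommand{\hw}{\hat w}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Liouville's theorem on the diffeomorphism group]{Liouville's theorem for the geodesic flow on the diffeomorphism group of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the geodesic equations of the right-invariant $H^{3/2}$ metric and of the Weil--Petersson metric on the diffeomorphism group of the circle define global flows which preserve the Gibbs measure of the kinetic energy. Almost every initial velocity, although it is not even in $H^1$, gives rise to a unique log-Lipschitz solution. At no other order is the geodesic vector field defined on the Gibbs measure. In the Weil--Petersson case the new flow is the limit, as $g\to\infty$, of the geodesic flows on the moduli spaces of closed surfaces of genus $g$.
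\end{abstract}
\maketitle

\section{Introduction}

The group $\Diff$ of smooth orientation-preserving diffeomorphisms of the circle $\Circle$ is the basic test case for Riemannian geometry in infinite dimensions. Constantin and Kolev \cite{CK} asked which classical theorems survive on it. For the right-invariant $H^k$ metrics with $k\ge1$ they showed that geodesics exist and that the exponential map is a local chart. Escher and Kolev \cite{EK1,EK2} extended the theory to $H^s$ metrics of fractional order, with global existence for $s>3/2$. At the critical order $s=3/2$, global existence of smooth geodesics is due to Preston and Washabaugh \cite{PW} for the Weil--Petersson metric and to Bauer, Kolev and Preston \cite{BKP} in general. Gay-Balmaz and Ratiu \cite{GR} treated Weil--Petersson geodesics of finite energy.

These results concern individual geodesics. The study of a geodesic flow as a dynamical system starts from Liouville's theorem, which has had no counterpart on $\Diff$. The natural candidate for the invariant measure\footnote{On a finite-dimensional unimodular group, the Liouville measure reduces by right translation to the Lebesgue measure $du$ on the Lie algebra. The Euler equation preserves both $du$ and the energy.} is the Gibbs measure $Z^{-1}\exp(-\frac12\langle u,u\rangle)\,du$ on the Lie algebra. This Gaussian measure lives on velocities of infinite energy, and the geodesic equation is quasilinear, with no dispersion to compensate for rough data. For the Euler equation in the plane, the first example of an equation of this type \cite{Arn}, stationary weak solutions with white noise vorticity were constructed by Albeverio and Cruzeiro \cite{AC} and by Flandoli \cite{Fla}. These constructions give no uniqueness, hence no flow. Gibbs flows in the strong sense are familiar for dispersive equations since the work of Bourgain \cite{Bou}. We know of none for a right-invariant metric on a diffeomorphism group.

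In this paper we show that Liouville's theorem holds on $\Diff$ at the order $3/2$. Almost every initial velocity generates a unique global geodesic, the resulting flow preserves the Gibbs measure, and the classical geodesics are its zero-temperature limit. The typical velocity is log-Lipschitz but not in $H^1$, and the geodesics are curves of H\"older homeomorphisms.\footnote{The same Gaussian field, made white in time, drives Malliavin's Brownian motion on the homeomorphisms of the circle \cite{Mal}. Here only the initial velocity is random.} At every other order the geodesic vector field itself diverges on the Gibbs measure.

We then identify the new flow as a limit of finite-dimensional geodesic flows. The quotient of $\Diff$ by the M\"obius group lies in the universal Teichm\"uller space, and its metric of order $3/2$ is the formal analogue of the Weil--Petersson metric on the moduli space $\mathcal M_g$ of closed surfaces \cite{NV,TT}. We turn this analogy into a limit theorem. Seen from a random point of the surface, a random geodesic of $\mathcal M_g$ of speed $\sqrt{6g-6}$ converges as $g\to\infty$ to a random geodesic of our flow. The flow on $\mathcal M_g$ is understood for fixed $g$ through the work of Burns, Masur and Wilkinson \cite{BMW}, and random surfaces of large genus through that of Mirzakhani \cite{Mir}, but its dynamics in large genus does not seem to have been described.

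Section 2 gives a meaning to the geodesic equation for rough velocities. Section 3 contains the uniqueness theorem on which everything else depends. The invariant measure and its flow are the subject of Section 4, and the large genus limit is proved in Section 5. The metrics of other orders are discussed in the final section.

\section{The geodesic equation at the critical order}

We take $\Circle=\R/2\pi\mathbb Z$ and write a real vector field as $u=\sum_k\hu_ke^{ikx}$. Let $P_N$ be the projection on the modes $\abs k\le N$, let $(u,v)$ be the $L^2$ product for $dx/2\pi$, and put
\begin{equation*}
\jb k=1+\abs k,\qquad \norm u_\sigma^2=\sum_k\jb k^{2\sigma}\abs{\hu_k}^2 .
\end{equation*}
The space $\LL$ of log-Lipschitz functions, with the norm
\begin{equation*}
\norm u_{\LL}=\norm u_{L^\infty}+\sup_{x,\ 0<\abs h\le1}\frac{\abs{u(x+h)-u(x)}}{\abs h\log(e/\abs h)},
\end{equation*}
embeds in $H^\sigma$ for every $\sigma<1$.

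A Fourier multiplier $A$ with even symbol $a\ge0$ defines the inner product $\langle u,v\rangle_A=(Au,v)$, and by right translation a metric on $\Diff$. A curve $\varphi$ is a geodesic when its velocity $u=\partial_t\varphi\circ\varphi^{-1}$ satisfies
\begin{equation}\label{Euler}
m_t+um_x+2u_xm=0,\qquad m=Au .
\end{equation}
We call the symbol \emph{critical} if
\begin{equation*}
a(k)=\abs k^3+r(k),\qquad \sup_k\abs{r(k+1)-r(k)}<\infty,
\end{equation*}
and if either $a>0$ everywhere or $a(k)=\abs k^3-\abs k$. The first case includes the $H^{3/2}$ metric, $a(k)=(1+k^2)^{3/2}$. The second is the Weil--Petersson metric on the quotient of $\Diff$ by the M\"obius group, where we fix the M\"obius freedom by requiring $\hu_0=\hu_{\pm1}=0$. In both cases we let $\Lambda=\{k:a(k)>0\}$, and all velocities are assumed to have spectrum in $\Lambda$. Until the final section the symbol is critical, and constants may depend on it.

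Put
\begin{equation*}
\beta(p,q)=(p+2q)\,a(p)+(q+2p)\,a(q),
\end{equation*}
and let $b(p,q)=\beta(p,q)/a(p+q)$ if $p+q\in\Lambda$, and $b(p,q)=0$ otherwise. The function $b$ is symmetric and odd. After symmetrization,\footnote{The same device gives a meaning to the Euler equation with rough vorticity \cite{Sch,Fla}. In the Weil--Petersson case the modes $0,\pm1$ of \eqref{Euler} hold identically, by \eqref{WPsymbol} below.} equation \eqref{Euler} reads
\begin{equation}\label{EulerB}
u_t=B(u,u),\qquad B(u,v)^\wedge_k=-\frac i2\sum_{p+q=k}b(p,q)\,\hu_p\hat v_q .
\end{equation}
When $\abs{p+q}\ll\abs p$, each of the two terms of $\beta$ has size $p^4$. At the order $3/2$ they cancel up to size $\abs p\abs{p+q}^3$. A cancellation of this kind also underlies \cite{PW,BKP}.

\begin{lem}\label{symbol}
Let $b_0$ be the function $b$ attached to the symbol $\abs k^3$, so that $b_0(p,-p)=0$. For $k=p+q\ne0$,
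\begin{equation}\label{b0}
b_0(p,q)=\begin{cases}\sgn(k)\,(\abs p+\abs q),& pq\le0,\\[1mm]
k-\dfrac{2pq}{k}-\dfrac{2p^2q^2}{k^3},& pq\ge0 .\end{cases}
\end{equation}
For every critical symbol and all $p,q$,
\begin{equation}\label{bbound}
\abs{b-b_0}\le C\,\frac{\abs p+\abs q}{\jb{p+q}^2},\qquad \abs b\le C(\abs p+\abs q).
\end{equation}
\end{lem}

\begin{proof}
Formula \eqref{b0} follows by symmetry and oddness from the identities
\begin{align*}
(p+2q)p^3-(q+2p)q^3&=(p-q)k^3,\\
(p+2q)p^3+(q+2p)q^3&=k^4-2pqk^2-2p^2q^2 .
\end{align*}
It gives $\abs{b_0}\le\abs p+\abs q$. If $k=0$ then $b=b_0=0$, and if $k\notin\Lambda$ then $b=0$ and $\abs k\le1$, so \eqref{bbound} holds in these cases. Otherwise
\begin{equation*}
a(k)(b-b_0)=k\bigl(2r(p)+r(q)\bigr)+p\bigl(r(q)-r(-p)\bigr)-r(k)\,b_0 .
\end{equation*}
Since $r$ is Lipschitz, the right-hand side is $O(\abs k(\abs p+\abs q))$, while $a(k)\ge c\abs k^3$.
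\end{proof}

For the Weil--Petersson symbol the first identity above gives
\begin{equation}\label{WPsymbol}
\beta(p,q)=\sgn(p+q)\,(\abs p+\abs q)\,a(p+q),\qquad pq\le0 .
\end{equation}

\begin{lem}\label{cont}
The series in \eqref{EulerB} converge absolutely for $u,v\in H^{1/2}$, and
\begin{align}
\abs{B(u,v)^\wedge_k}&\le C\jb k^{1/2}\norm u_{1/2}\norm v_{1/2},\label{coef}\\
\abs{(B(u,v),w)}&\le C\norm u_{3/4}\norm v_{3/4}\norm w_{3/4}.\label{tri}
\end{align}
\end{lem}

\begin{proof}
If $k=p+q$, the two largest of $\abs p,\abs q,\abs k$ are comparable. Hence
\begin{equation*}
\abs{b(p,q)}\le C\bigl(\jb p^{1/2}\jb q^{1/2}+\jb p^{1/2}\jb k^{1/2}+\jb q^{1/2}\jb k^{1/2}\bigr).
\end{equation*}
The Cauchy--Schwarz inequality gives \eqref{coef}. Young's inequality and the bound $\sum\abs{\hu_k}\le C\norm u_{3/4}$ give \eqref{tri}.
\end{proof}

In particular $B(P_Nu,P_Nu)\to B(u,u)$ in $H^{-3/4}$ for $u\in H^{3/4}$, so no renormalization is involved. A \emph{log-Lipschitz solution} on an interval $J$ is a curve
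\begin{equation*}
u\in C(J;H^{3/4})\cap L^1_{\mathrm{loc}}(J;\LL)
\end{equation*}
which satisfies \eqref{EulerB}. By Osgood's theorem, the equation $\partial_t\varphi_t=u(t)\circ\varphi_t$, $\varphi_0=\mathrm{Id}$, then has a unique solution, which we call the \emph{geodesic} with velocity $u$. We shall use two standard consequences of Osgood's lemma \cite[Chapter 3]{BCD}. First, $\varphi_t$ is a homeomorphism of $\Circle$, and $\varphi_t^{\pm1}$ are H\"older continuous with exponent
\begin{equation}\label{Holder}
\exp\Bigl(-\Bigl|\int_0^t\norm{u(t')}_{\LL}\,dt'\Bigr|\Bigr).
\end{equation}
Second, if a sequence of log-Lipschitz solutions converges to another one in $L^1_{\mathrm{loc}}(J;L^\infty)$, then the geodesics converge locally uniformly in $(t,x)$.

\section{Uniqueness of log-Lipschitz geodesics}

Equation \eqref{EulerB} is invariant under $u(t)\mapsto-u(-t)$, so it is enough to consider positive times.

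\begin{thm}\label{unique}
Let $u,v$ be log-Lipschitz solutions on $[0,T]$, and let
\begin{equation*}
\kappa=C\int_0^T\norm{u+v}_{\LL}\bigl(1+\norm{u-v}_{3/4}^2\bigr)\,dt,
\end{equation*}
where $C$ is a suitable constant. If $\norm{u(0)-v(0)}_0\le\exp(-e^\kappa)$, then
\begin{equation*}
\norm{u(t)-v(t)}_0\le\norm{u(0)-v(0)}_0^{\exp(-\kappa)},\qquad 0\le t\le T.
\end{equation*}
In particular, a log-Lipschitz solution is determined by its initial value.
\end{thm}

We shall argue as Yudovich did for the Euler equation \cite{Yud}. This requires an $L^2$ estimate in which only $U$ and $U_x$ appear, and not the Hilbert transform of $U_x$, although $A$ is nonlocal.

\begin{lem}\label{key}
For smooth real $U$ and real $w\in H^{3/4}$,
\begin{equation*}
\abs{(B(U,w),w)}\le C\norm U_{C^1}\norm w_0^2 .
\end{equation*}
\end{lem}

\begin{proof}
By \eqref{tri} we may assume that $w$ is a trigonometric polynomial. We have
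\begin{equation*}
(B(U,w),w)=-\frac i2\sum_{p+q+l=0}b(p,q)\,\hat U_p\hw_q\hw_l .
\end{equation*}
By \eqref{bbound}, $\abs{b-b_0}\le C\jb p\jb l^{-1}$. Applying the Cauchy--Schwarz inequality in $p$ and then in $l$, we see that $b-b_0$ contributes at most $C\norm U_1\norm w_0^2$. The same bound holds for the terms of $b_0$ with $ql=0$, in which $\abs{b_0}\le\abs p$. What remains is
\begin{equation*}
-\frac i4\sum_{\substack{p+q+l=0\\ ql\neq0}}S(q,l)\,\hat U_p\hw_q\hw_l,\qquad S(q,l)=b_0(p,q)+b_0(p,l).
\end{equation*}

If $q,l<0$, then $p=\abs q+\abs l$ and \eqref{b0} gives $S=(p+\abs q)+(p+\abs l)=3p$. By oddness, $S=3p$ whenever $ql>0$. These terms add up to the mean value of $-\frac34U_x(w_+^2+w_-^2)$, where $w_\pm$ are the parts of $w$ of positive and negative frequency. They are thus bounded by $\norm{U_x}_{L^\infty}\norm w_0^2$.

Suppose next that $0<q\le k=-l$, and let $\theta=q/k$. Then $p=k-q\ge0$ and
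\begin{equation*}
S=\Bigl(k-\frac{2pq}k-\frac{2p^2q^2}{k^3}\Bigr)-(p+k)=-p\,(1+2\theta+2\theta^2-2\theta^3).
\end{equation*}
By symmetry and oddness the last expression is valid whenever $ql<0$, with $\theta=\min(\abs q,\abs l)/\max(\abs q,\abs l)$. Hence the terms with $ql<0$ add up to $\frac12(I_0+2I_1+2I_2-2I_3)$, where
\begin{equation*}
I_n=\sum_{q,k>0}e^{-n\abs{\log q-\log k}}\,(U_x)^\wedge_{k-q}\,\hw_q\overline{\hw_k}.
\end{equation*}
Now $e^{-n\abs{\log q-\log k}}=\int(q/k)^{i\eta}\,d\nu_n(\eta)$, where $\nu_n$ is the Cauchy distribution of scale $n$ and $\nu_0=\delta_0$. Therefore
\begin{equation*}
I_n=\int\bigl(U_x,\abs{w^\eta}^2\bigr)\,d\nu_n(\eta),\qquad w^\eta=\sum_{q>0}q^{i\eta}\,\hw_qe^{iqx}.
\end{equation*}
Since $\norm{w^\eta}_0\le\norm w_0$, we obtain $\abs{I_n}\le\norm{U_x}_{L^\infty}\norm w_0^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let $U=u+v$, $w=u-v$ and $y=\norm w_0^2$. Then $w_t=B(U,w)$. By \eqref{tri}, $w$ is a $C^1$ curve in $H^{-3/4}$ as well as a continuous curve in $H^{3/4}$, so that $y'=2(B(U,w),w)$. Let $U^\varepsilon$ be a mollification of $U$ at scale $\varepsilon\le1$. We have
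\begin{equation*}
\norm{U^\varepsilon}_{C^1}\le C\log(e/\varepsilon)\norm U_{\LL},\qquad
\norm{U-U^\varepsilon}_{3/4}\le C\varepsilon^{1/8}\norm U_{\LL}.
\end{equation*}
Apply Lemma \ref{key} to $U^\varepsilon$ and \eqref{tri} to $U-U^\varepsilon$, with $\varepsilon=e^{-8L}$. For almost every $t$ and all $L\ge1$ this gives
\begin{equation*}
y'\le\lambda(t)\,(Ly+e^{-L}),\qquad \lambda=C\norm U_{\LL}\bigl(1+\norm w_{3/4}^2\bigr).
\end{equation*}
The same inequality holds for $y_\delta=y+\delta$ with $\delta>0$. As long as $y_\delta\le1/e$ we may take $L=\log(1/y_\delta)$, and we find $(\log\log(1/y_\delta))'\ge-2\lambda$. With $\kappa=2\int_0^T\lambda\,dt$ it follows that
\begin{equation*}
\log\frac1{y_\delta(t)}\ge e^{-\kappa}\log\frac1{y_\delta(0)} .
\end{equation*}
For small $\delta$ the right-hand side exceeds $1$ by assumption, so this inequality persists on $[0,T]$. It remains to let $\delta\to0$.
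\end{proof}

\section{The Liouville measure and its flow}

Let $\mu$ be the Gaussian measure $Z^{-1}\exp(-\frac12\langle u,u\rangle_A)\,du$. Under $\mu$ the coefficients $\hu_k$ with $k\ge0$, $k\in\Lambda$, are independent centered Gaussian variables, circular complex for $k>0$ and real for $k=0$, with
\begin{equation*}
\E\abs{\hu_k}^2=1/a(k).
\end{equation*}
Almost surely $u$ belongs to $H^\sigma$ for every $\sigma<1$, but not to $H^1$.

Denote by $\mathcal S$ the set of log-Lipschitz solutions on $\R$, and by $\Sigma$ the set of their initial values. By Theorem \ref{unique}, $\Phi_t:u(0)\mapsto u(t)$ is a one-parameter group of bijections of $\Sigma$. Now $\mathcal S$ is a Borel subset of $C(\R;H^{3/4})$, because \eqref{EulerB} is a closed condition and the $\LL$ norm is lower semicontinuous. Evaluation at $t=0$ is continuous and injective on $\mathcal S$. By the Lusin--Souslin theorem \cite[Theorem 15.1]{Kec}, $\Sigma$ is a Borel set and $(t,u_0)\mapsto\Phi_tu_0$ is a Borel map.

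\begin{thm}\label{main}
For every critical symbol the following hold.
\begin{enumerate}
\item We have $\mu(\Sigma)=1$, and every $\Phi_t$ preserves $\mu$.
\item For $\mu$-almost every $u_0$ there is $c>0$ such that the geodesic with initial velocity $u_0$ consists of homeomorphisms $\varphi_t$ for which $\varphi_t^{\pm1}$ are H\"older continuous with exponent $e^{-c(1+\abs t)}$.
\item Every velocity $v\in H^{3/2}$ belongs to $\Sigma$. For each $\varepsilon>0$, so does $v+\varepsilon u_0$ for $\mu$-almost every $u_0$. As $\varepsilon\to0$,
\begin{equation*}
\sup_{\abs t\le T}\norm{\Phi_t(v+\varepsilon u_0)-\Phi_tv}_0\to0\quad\text{in probability, for every }T .
\end{equation*}
\end{enumerate}
\end{thm}

By uniqueness, the smooth geodesics of \cite{PW,BKP} are orbits of $\Phi$. The first step of the proof is to check that $\mu$ is carried by the uniqueness class.

\begin{lem}\label{tail}
We have $H^{3/2}\subset\LL$ continuously, and $\mu(\norm u_{\LL}>\lambda)\le Ce^{-c\lambda^2}$ for all $\lambda>0$.
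\end{lem}

\begin{proof}
Let
\begin{equation*}
M(u)=\abs{\hu_0}+\sup_{N\ge2}\frac{\norm{\partial_xP_Nu}_{L^\infty}}{\log N}.
\end{equation*}
The block $u_j=(P_{2^{j+1}}-P_{2^j})u$, $j\ge1$, has no frequencies below $2^j$. Bohr's inequality therefore gives $\norm{u_j}_{L^\infty}\le C2^{-j}\norm{\partial_xu_j}_{L^\infty}\le Cj2^{-j}M$. For $2^{-n}<\abs h\le2^{1-n}$ we deduce
\begin{equation*}
\abs{u(x+h)-u(x)}\le\abs h\,nM+C\sum_{j\ge n}j2^{-j}M\le C\abs h\,nM .
\end{equation*}
Thus $\norm u_{\LL}\le CM(u)$. The Cauchy--Schwarz inequality gives $M(u)\le C\norm u_{3/2}$, which is the first claim.

Under $\mu$, the variable $\partial_xP_Nu(x)$ is Gaussian with variance at most $C\log N$. By Bernstein's inequality, the supremum of a trigonometric polynomial of degree $N$ is at most twice its maximum on $8N$ equidistant points. Hence
\begin{equation*}
\mu\bigl(\norm{\partial_xP_Nu}_{L^\infty}>\lambda\log N\bigr)\le16\,N^{1-c\lambda^2},
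\end{equation*}
and summation over $N\ge2$ proves the second claim.
\end{proof}

The next result is a compactness argument in the manner of \cite{AC,BTT}. We state it under second moment assumptions only, as these are what Section 5 will provide. Let $\mathcal X$ be the space of curves in $L^2_{\mathrm{loc}}(\R;H^{3/4})$ whose Fourier coefficients are continuous in time. Convergence in $\mathcal X$ means convergence in $L^2_{\mathrm{loc}}(\R;H^{3/4})$ together with locally uniform convergence of each coefficient. This is a Polish space, and $\mathcal S$ is a Borel subset of it, again by the Lusin--Souslin theorem.

\begin{prop}\label{compact}
Let $u^j$ be random elements of $C(\R;H^{3/4})$ such that
\begin{enumerate}
\item[(a)] the modes $\abs k\le N_j$ of \eqref{EulerB} hold for $u^j$, where $N_j\to\infty$;
\item[(b)] the law of $u^j(t)$ does not depend on $t$, and $\E\abs{\hu^j_k(t)}^2\le1/a(k)$ for $k\in\Lambda$;
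\item[(c)] the Fourier coefficients of $u^j(0)$ converge jointly in law to those of $\mu$.
\end{enumerate}
Then $(u^j)$ is tight in $\mathcal X$. Every limit in law $u$ of a subsequence lies almost surely in $\mathcal S$, and $u(t)$ has law $\mu$ for every $t$.
\end{prop}

\begin{proof}
For fixed $k$, the variables $\abs{\hu_k^j(0)}^2$ converge in law, and their means do not exceed the mean of the limit. They are therefore uniformly integrable. Since $\sum_\Lambda\jb k/a(k)<\infty$, so are the variables $Y^j(t)=\norm{u^j(t)}_{1/2}^2$. By \eqref{coef}, for $N_j\ge\abs k$, for $t,t'\in[-T,T]$ and for every $R>0$,
\begin{equation*}
\abs{\hu^j_k(t)-\hu^j_k(t')}\le C_k\Bigl(R\abs{t-t'}+\int_{-T}^TY^j\,\mathbf 1_{\{Y^j>R\}}\,dt''\Bigr).
\end{equation*}
The expectation of the integral tends to $0$ as $R\to\infty$, uniformly in $j$. So each coefficient is tight in $C([-T,T])$. Moreover $\E\int_{-T}^T\norm{u^j}_{7/8}^2\,dt$ is bounded by (b). These two facts give tightness in $\mathcal X$.

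Let $u$ be a limit. Each $u(t)$ has law $\mu$ by (b) and (c). By \eqref{coef}, the identity
\begin{equation*}
\hu_k(t)=\hu_k(0)+\int_0^tB(u,u)^\wedge_k\,dt',\qquad t\in\R,
\end{equation*}
defines a closed subset of $\mathcal X$, so $u$ satisfies it almost surely for all $k$. Lemma \ref{tail} and Fubini's theorem show that $u\in L^1_{\mathrm{loc}}(\R;\LL)$ almost surely. Finally, by \eqref{coef}, H\"older's inequality and the Gaussian moment bounds,
\begin{equation*}
\E\sup_{\abs t\le T}\abs{\hu_k}^{16}\le\E\abs{\hu_k(0)}^{16}+16\int_{-T}^T\E\,\abs{\hu_k}^{15}\abs{B(u,u)^\wedge_k}\,dt\le C_T\jb k^{-22}.
\end{equation*}
Hence $\E\sup_{\abs t\le T}\abs{\hu_k}^2\le C_T\jb k^{-11/4}$, and $\sum_k\jb k^{3/2}\sup_{\abs t\le T}\abs{\hu_k}^2$ is almost surely finite. Thus $u\in C(\R;H^{3/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Consider the system
\begin{equation}\label{Galerkin}
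u_t=P_NB(u,u),\qquad u=P_Nu .
\end{equation}
It conserves $\langle u,u\rangle_A$, because $\beta(p,q)+\beta(q,l)+\beta(l,p)=0$ when $p+q+l=0$. Its solutions are therefore global. Its divergence is
\begin{equation*}
\sum_k\frac{\partial B(u,u)^\wedge_k}{\partial\hu_k}=-i\,\hu_0\sum_{\abs k\le N}b(0,k)=0,
\end{equation*}
since $b$ is odd. So \eqref{Galerkin} preserves the image of $\mu$ under $P_N$. The solutions with this initial law satisfy the assumptions of Proposition \ref{compact}, which yields a random $u\in\mathcal S$ such that every $u(t)$ has law $\mu$. In particular $\mu(\Sigma)=1$. Since $u(t)=\Phi_tu(0)$, the map $\Phi_t$ preserves $\mu$.

(2) The function $\norm\cdot_{\LL}$ is $\mu$-integrable. By Birkhoff's theorem,
\begin{equation*}
\int_{-t}^t\norm{\Phi_{t'}u_0}_{\LL}\,dt'\le c(u_0)(1+t),\qquad t\ge0,
\end{equation*}
for almost every $u_0$. The claim follows from \eqref{Holder}.

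(3) The solutions of \eqref{Galerkin} with data $P_Nv$ are bounded in $H^{3/2}$, and each of their coefficients is uniformly Lipschitz in time. A subsequence converges in $C(\R;H^{3/4})$ to a solution which is bounded in $H^{3/2}\subset\LL$. Thus $v\in\Sigma$.

The scaling $\Phi_t(\varepsilon u_0)=\varepsilon\,\Phi_{\varepsilon t}u_0$ shows that the law $\mu_\varepsilon$ of $\varepsilon u_0$ is also carried by $\Sigma$ and invariant. By the Cameron--Martin theorem, the law of $v+\varepsilon u_0$ has a density with respect to $\mu_\varepsilon$, and the square of this density has integral $\exp(\langle v,v\rangle_A/\varepsilon^2)$. So $v+\varepsilon u_0\in\Sigma$ almost surely. The Cauchy--Schwarz inequality and Lemma \ref{tail} give
\begin{equation*}
\mu\bigl(\norm{\Phi_t(v+\varepsilon u_0)}_{\LL}>\lambda\bigr)^2\le C\exp\Bigl(\frac{\langle v,v\rangle_A-c\lambda^2}{\varepsilon^2}\Bigr).
\end{equation*}
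All moments of $\norm{\Phi_t(v+\varepsilon u_0)}_{\LL}$ are thus bounded uniformly in $t\in\R$ and $\varepsilon\le1$. For the solutions issued from $v+\varepsilon u_0$ and from $v$, the quantity $\kappa$ of Theorem \ref{unique} therefore has bounded expectation. Their initial distance $\varepsilon\norm{u_0}_0$ tends to $0$, and Theorem \ref{unique} completes the proof.
\end{proof}

\section{The large genus limit of the Weil--Petersson flow}

In this section $a(k)=\abs k^3-\abs k$. On the unit disc $\D$ we write $\tau=\abs z^2$ and $\rho=1-\tau$. The hyperbolic metric is $\gamma_\D=4\rho^{-2}\abs{dz}^2$, and $d^2z$ is the Euclidean area element.

Let $X$ be a closed oriented surface of genus $g\ge2$, with a hyperbolic metric $\gamma$. A symmetric tensor $h$ is \emph{horizontal} if it is the real part of a holomorphic quadratic differential. Then $H=\gamma^{-1}h$ is trace-free, and we normalize the $L^2$ norm by
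\begin{equation*}
\norm h^2=\frac1{8\pi}\int_X\tr(H^2)\,dA_\gamma .
\end{equation*}
We rely on three known facts.
\begin{enumerate}
\item[(F1)] The projection of the space of hyperbolic metrics, with this $L^2$ metric, onto Teichm\"uller space, with the Weil--Petersson metric, is a Riemannian submersion. Its horizontal spaces are the spaces of horizontal tensors, of real dimension $6g-6$, and smooth curves have smooth horizontal lifts \cite{Tro}.
\item[(F2)] The moduli space $\mathcal M_g$ has finite volume. Almost every geodesic is defined for all time, so the geodesic flow preserves the Liouville probability measure on each sphere bundle of $\mathcal M_g$ \cite{Wol,BMW}.
\item[(F3)] Fix $R>0$. Choose a surface in $\mathcal M_g$ according to volume, and a point on it according to area. The probability that the injectivity radius at this point is less than $R$ tends to $0$ as $g\to\infty$ (\cite[Section 4.4]{Mir}, \cite[Corollary 3]{Monk}).
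\end{enumerate}

A unit tangent vector $\xi$ of $(X,\gamma)$ determines an oriented Riemannian covering $\Pi:\D\to X$, which sends the unit vector along the positive axis at $0$ to $\xi$. Let $\Gamma$ be its group of deck transformations. To a horizontal tensor $h$ we associate a holomorphic function $\psi$ on $\D$ and a real vector field $u$ on $\Circle$ by
\begin{equation}\label{psi}
\Pi^*h=8\re(\psi\,dz^2),\qquad \psi(z)=\frac1{2i}\sum_{n\ge2}a(n)\,\hu_nz^{n-2}.
\end{equation}
The eigenvalues of $H$ are $\pm2\rho^2\abs\psi$, so that\footnote{Over the whole disc the integral in \eqref{norm} would equal $\langle u,u\rangle_A$. This explains the normalization.}
\begin{equation}\label{norm}
\norm h^2=\frac4\pi\int_{\D/\Gamma}\abs\psi^2\rho^2\,d^2z=\frac1\pi\int_X\rho^4\abs\psi^2\,dA_\gamma .
\end{equation}

Now let $\gamma_t$, $t\in\R$, be the horizontal lift of a complete Weil--Petersson geodesic, and let $H_t=\gamma_t^{-1}\dot\gamma_t$. Transport $\xi$, without moving its base point, by $\dot\xi_t=-\frac12H_t\xi_t$. This transport is a linear isometry from $\gamma_0$ to $\gamma_t$ on each tangent plane, and $dA_{\gamma_t}$ is constant because $\tr H_t=0$. It therefore preserves the natural probability measures $d\xi$ on the unit tangent bundles of $X$.

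The triple $(\gamma_t,\dot\gamma_t,\xi_t)$ determines $\Pi_t$, $\Gamma_t$, $\psi(t)$ and $u(t)$ as above. Let $f_t:\D\to\D$ be the diffeomorphism with $\Pi_t\circ f_t=\Pi_0$ and $f_t(0)=0$. It is quasiconformal and conjugates $\Gamma_0$ to $\Gamma_t$. Its boundary value $\varphi_t$, a homeomorphism of $\Circle$, represents the geodesic in the universal Teichm\"uller space.

\begin{thm}\label{orbit}
For every complete Weil--Petersson geodesic and every $\xi$, the curve $u$ is a log-Lipschitz solution of \eqref{EulerB}, and $\varphi_t$ is the geodesic with velocity $u$.
\end{thm}

\begin{proof}
The function $\rho^2\abs\psi$ descends to $X$, so it is bounded, locally uniformly in $t$. The function $v=\sum_{n\ge2}\hu_nz^{n+1}$ satisfies $v'''=2i\psi$. Hence $\abs{v'}\le C\log(e/\rho)$, and $v$ is log-Lipschitz on the closed disc. On the circle $u=2\re(\bar zv)$. So $u(t)$ is locally bounded in $\LL$. Its coefficients are smooth in $t$, and therefore $u\in C(\R;H^{3/4})$.

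\emph{The velocity of $f_t$.} We extend $u$ to the disc by the field
\begin{equation*}
V=i\sum_{p\ge2}\bigl(\hu_pz^{p+1}+\hu_{-p}\,\bar z^{p-1}w_p\bigr),\qquad w_p=1+(p-1)\rho+\tfrac12p(p-1)\rho^2 .
\end{equation*}
The functions $\abs z^{p-1}w_p$ are uniformly bounded on $\D$. So $V$ is continuous on $\overline\D$, and bounded locally uniformly in $t$. On the circle $V=izu$. Since $dw_p/d\rho=(p-1)(1+p\rho)$, differentiation gives
\begin{gather*}
V_{\bar z}=\rho^2\,\overline\psi,\qquad
V_z=i\sum_{p\ge2}\bigl((p+1)\hu_pz^p-(p-1)(1+p\rho)\,\hu_{-p}\bar z^p\bigr),\\
V_z+\frac{2\bar zV}\rho=i\sum_{p\ge2}\Bigl(p-1+\frac2\rho\Bigr)\bigl(\hu_pz^p+\hu_{-p}\bar z^p\bigr).
\end{gather*}
The last expression is purely imaginary.\footnote{This is the observation of Ahlfors \cite{Ahl} that harmonic Beltrami differentials preserve hyperbolic area to first order.} The Lie derivative of the metric is therefore
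\begin{equation*}
\mathcal L_V\gamma_\D=\frac8{\rho^2}\Bigl[\re\Bigl(V_z+\frac{2\bar zV}\rho\Bigr)\abs{dz}^2+\re\bigl(\overline{V_{\bar z}}\,dz^2\bigr)\Bigr]=\Pi_t^*\dot\gamma_t .
\end{equation*}
On the other hand, let $W=\partial_tf_t\circ f_t^{-1}$. Differentiating $f_t^*\gamma_\D=\Pi_0^*\gamma_t$ we get $\mathcal L_W\gamma_\D=\Pi_t^*\dot\gamma_t$. So $W-V$ is a Killing field. Both $W$ and $V$ vanish at $0$. There $Df_t=d\Pi_t^{-1}d\Pi_0$ and $\partial_t\,d\Pi_t=-\frac12H_t\,d\Pi_t$, so that $DW(0)=\frac12d\Pi_t^{-1}H_t\,d\Pi_t$ is symmetric. The matrix $DV(0)$ is symmetric too, because $V_z(0)=0$. Hence $W=V$. Letting $z$ tend to the circle in
\begin{equation*}
f_t(z)=z+\int_0^tV(t',f_{t'}(z))\,dt',
\end{equation*}
we find that $\varphi_t$ is the flow of $u$.

\emph{The geodesic equation on $X$.} By (F1), $\gamma_t$ is a critical point of $\iint\tr(H_t^2)\,dA\,dt$ among curves of hyperbolic metrics. Consider a compactly supported horizontal variation $\delta\gamma_t=\gamma_tY_t$. Then $\delta H=\dot Y+[H,Y]$ and $\delta(dA)=0$. Since $dA$ does not depend on $t$, we obtain $\int_X\tr(\dot HY)\,dA=0$ at each time. Now $\gamma^{-1}\ddot\gamma=\dot H+H^2$, and $H^2$ is a scalar matrix while $\tr Y=0$. Thus $\ddot\gamma_t$ is orthogonal to all horizontal tensors.

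Differentiating $f_t^*\Pi_t^*\dot\gamma_t=\Pi_0^*\dot\gamma_t$ gives $\Pi_t^*\ddot\gamma_t=(\partial_t+\mathcal L_V)\,\Pi_t^*\dot\gamma_t$. The $dz^2$ component of this tensor is $4\Theta$, where
\begin{equation*}
\Theta=\partial_t\psi+V\psi'+2V_z\psi .
\end{equation*}
So $\Theta\,dz^2$ is $\Gamma_t$-invariant, $\rho^2\Theta$ is bounded, and $\Theta$ is orthogonal on $\D/\Gamma_t$ to the holomorphic quadratic differentials. We test it against the Poincar\'e series $\sum_{T\in\Gamma_t}(Tz)^{n-2}T'(z)^2$, which converges in $L^1(\D/\Gamma_t)$, and unfold. The result is
\begin{equation}\label{orth}
\int_\D\Theta\,\bar z^{\,n-2}\rho^2\,d^2z=0,\qquad n\ge2 .
\end{equation}

\emph{The geodesic equation on $\Circle$.} Let $z^{n-2}\theta_n(\tau)$ be the component of $\Theta$ of angular frequency $n-2$. Inserting the series for $\psi$, $V$ and $V_z$, we get
\begin{equation*}
2i\,\theta_n=a(n)\frac{d\hu_n}{dt}+i\sum_{p+q=n}(q+2p)\,a(q)\,\hu_p\hu_q+i\sum_{q-p=n}a(q)\,e_{p,q}\,\hu_q\hu_{-p},
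\end{equation*}
where $p,q\ge2$ in both sums, and
\begin{equation*}
e_{p,q}=(q-2)\,\tau^{p-1}w_p-2(p-1)\,\tau^p(1+p\rho).
\end{equation*}
Equation \eqref{orth} says that $\int_0^1\theta_n\tau^{n-2}\rho^2\,d\tau=0$. We use
\begin{equation*}
\int_0^1\tau^{q-2}\rho\,d\tau=\frac{q+1}{a(q)},\qquad\int_0^1\tau^{q-2}\rho^2\,d\tau=\frac2{a(q)} .
\end{equation*}
For $q=n+p$, an integration by parts in the first term of $e_{p,q}$ gives
\begin{equation*}
\int_0^1e_{p,q}\,\tau^{n-2}\rho^2\,d\tau=\int_0^1\tau^{q-2}\bigl(2\rho+(p-1)\rho^2\bigr)\,d\tau=\frac{2(p+q)}{a(q)} .
\end{equation*}
The same integral with $\abs{e_{p,q}}$ is $O(q^{-2})$, because $p<q$ and $\int_0^1\tau^{q-3}\rho^m\,d\tau=O(q^{-m-1})$. As $u\in H^{1/2}$, we may integrate term by term, and we obtain
\begin{equation*}
\frac{d\hu_n}{dt}=-\frac i{a(n)}\sum_{p+q=n}(q+2p)\,a(q)\,\hu_p\hu_q-i\sum_{q-p=n}(p+q)\,\hu_q\hu_{-p}.
\end{equation*}
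By \eqref{WPsymbol}, the right-hand side is $B(u,u)^\wedge_n$.
\end{proof}

Thus the flow $\Phi$ contains the complete Weil--Petersson geodesics of all closed surfaces. We now choose such a geodesic at random, from the Liouville measure on the sphere bundle of $\mathcal M_g$ of radius $\sqrt{6g-6}$. This speed corresponds to the energy $\frac12$ per degree of freedom. Write $\varphi^\xi$ for the curve of boundary maps seen from $\xi$, and $\varphi^{u_0}$ for the geodesic with initial velocity $u_0\in\Sigma$. Both are elements of $C(\R\times\Circle;\Circle)$, which carries the topology of locally uniform convergence.

\begin{thm}\label{limit}
For every bounded continuous function $F$ on $C(\R\times\Circle;\Circle)$,
\begin{equation*}
\int F(\varphi^\xi)\,d\xi\longrightarrow\int F(\varphi^{u_0})\,d\mu(u_0)\quad\text{in probability, as }g\to\infty .
\end{equation*}
In particular, if $\xi$ is also chosen at random, then $\varphi^\xi$ converges in law to the geodesic whose initial velocity has law $\mu$.
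\end{thm}

\begin{proof}
Given the geodesic, choose two independent vectors $\xi,\tilde\xi$ with law $d\xi$, and let $u^g,\tilde u^g\in\mathcal S$ be the corresponding velocities. We verify the assumptions of Proposition \ref{compact}. Assumption (a) follows from Theorem \ref{orbit}.

The law of $u^g(t)$ is independent of $t$, by (F2) and because the transport of $\xi$ preserves $d\xi$. The M\"obius group acts on the vectors $\xi$, preserving $d\xi$ and replacing $\psi$ by $(\psi\circ\alpha)\,\alpha'^2$. Hence $\E\,\rho^4\abs{\psi(z)}^2$ is independent of $z$. By \eqref{norm} it equals
\begin{equation*}
\frac{\pi\,(6g-6)}{4\pi(g-1)}=\frac32 .
\end{equation*}
We average over circles and compare with $\frac32\rho^{-4}=\frac14\sum_{n\ge2}a(n)\tau^{n-2}$. By \eqref{psi} this gives $\E\abs{\hu^g_n}^2=1/a(n)$ for all $n\ge2$ and all $g$. This proves (b).

We claim next that the coefficients of $(u^g(0),\tilde u^g(0))$ converge in law to those of $\mu\otimes\mu$, which includes (c). Given $\gamma_0$, we may write $\dot\gamma_0=\sqrt{6g-6}\,h/\norm h$, where $h$ is a standard Gaussian horizontal tensor. Since $\sqrt{6g-6}/\norm h\to1$ in probability, we may replace $\dot\gamma_0$ by $h$. Then, given $\gamma_0$ and $\xi$, the function $\psi$ is a circular complex Gaussian process. Its covariance $\E\,\psi(z)\overline{\psi(w)}$ is $2K_\Gamma(z,w)$, where $K_\Gamma$ is the reproducing kernel of the norm \eqref{norm}. By \cite[Chapter III]{Kra},
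\begin{equation*}
K_\Gamma(z,w)=\sum_{T\in\Gamma}K(Tz,w)\,T'(z)^2,\qquad K(z,w)=\frac{3}{4(1-z\bar w)^4}.
\end{equation*}
In terms of the hyperbolic distance $d$,
\begin{equation*}
\rho(z)^2\rho(w)^2\,\bigl|K(Tz,w)\,T'(z)^2\bigr|=\tfrac34\cosh^{-4}\bigl(\tfrac12d(Tz,w)\bigr)\le12\,e^{-2d(Tz,w)} .
\end{equation*}
The function attached to $\tilde\xi$ is $\tilde\psi=(\psi\circ\alpha)\,\alpha'^2$ for some M\"obius map $\alpha$.

Fix $R\ge1$. With probability tending to $1$, the injectivity radii at the base points of $\xi$ and $\tilde\xi$ are at least $R$, by (F3). With probability tending to $1$ these two points are also at distance at least $R$, since the area of $X$ tends to infinity. On this event the unit balls around the points $T0$ are disjoint, so that
\begin{equation*}
\sum_{T\ne\mathrm{Id}}e^{-2d(T0,0)}+\sum_{T}e^{-2d(T0,\alpha0)}\le C\int_{R-1}^\infty e^{-2r}\sinh r\,dr\le Ce^{-R}.
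\end{equation*}
On compact subsets of $\D\times\D$, the conditional covariance of $\psi$ is therefore $2K+O(e^{-R})$. The same holds for $\tilde\psi$ by symmetry, and the cross covariance is $O(e^{-R})$. As $R$ is arbitrary, the Taylor coefficients of $\psi$ and $\tilde\psi$ converge in law to those of two independent Gaussian analytic functions with covariance
\begin{equation*}
2K(z,w)=\frac14\sum_{n\ge2}a(n)(z\bar w)^{n-2}.
\end{equation*}
By \eqref{psi}, this is the claim.

By Proposition \ref{compact}, the pair $(u^g,\tilde u^g)$ is tight in $\mathcal X\times\mathcal X$, and every limit is a pair of elements of $\mathcal S$. These are the orbits under $\Phi$ of their initial values, which have law $\mu\otimes\mu$. So the limit is unique, and its two components are independent. As noted at the end of Section 2, the map from velocities to geodesics is continuous on $\mathcal S$ for the topology of $\mathcal X$. With $m=\int F(\varphi^{u_0})\,d\mu$, we conclude that
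\begin{equation*}
\E\int F(\varphi^\xi)\,d\xi\to m,\qquad
\E\Bigl(\int F(\varphi^\xi)\,d\xi\Bigr)^2=\E\,F(\varphi^\xi)F(\varphi^{\tilde\xi})\to m^2 .
\end{equation*}
The theorem follows from Chebyshev's inequality.
\end{proof}

\section{Comments}

It remains to explain why the order $3/2$ was singled out. Let $a$ be any even positive symbol, with no assumption on its growth. The measure $\mu$ still makes sense on formal Fourier series, and $B(P_Nu,P_Nu)$ is still given by \eqref{EulerB}. The least that one can ask of the geodesic vector field is that the first mode
\begin{equation*}
Z_N=B(P_Nu,P_Nu)^\wedge_1
\end{equation*}
remain bounded in probability as $N\to\infty$. This already determines the order.

\begin{thm}\label{rigid}
If $Z_N$ is bounded in probability under $\mu$, then $a(k)/\abs k^3$ has a finite positive limit as $\abs k\to\infty$. For the $H^s$ metric with $s\ne3/2$, we have $\E\abs{Z_N}^2\sim(2s-3)^2N/a(1)^2$.
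\end{thm}

\begin{proof}
We have
\begin{equation*}
Z_N=-\frac i{a(1)}\sum_{n=0}^{N-1}\bigl((n+2)\,a(n)-(n-1)\,a(n+1)\bigr)\,\hu_{n+1}\hu_{-n},
\end{equation*}
and the terms of this sum are orthogonal in $L^2(\mu)$. For $n\ge2$ write $a(n)=(n^3-n)e^{\vartheta_n}$. Then, for $N\ge2$,
\begin{equation*}
a(1)^2\,\E\abs{Z_N}^2=C+4\sum_{n=2}^{N-1}(n-1)(n+2)\sinh^2\frac{\vartheta_{n+1}-\vartheta_n}2 .
\end{equation*}
The $L^4$ and $L^2$ norms of a quadratic polynomial in Gaussian variables are comparable, with a universal constant. By the Paley--Zygmund inequality, $Z_N$ is bounded in probability only if it is bounded in $L^2$. In that case $\sum n^2(\vartheta_{n+1}-\vartheta_n)^2<\infty$. Hence $\sum\abs{\vartheta_{n+1}-\vartheta_n}<\infty$, and $\vartheta_n$ converges. For $a(n)=(1+n^2)^s$ we have $\vartheta_{n+1}-\vartheta_n\sim(2s-3)/n$, which gives the second assertion.
\end{proof}

In particular, for the metrics of integer order studied in \cite{CK}, including the Camassa--Holm metric, the geodesic vector field is not defined on the Gibbs measure. This does not exclude invariant measures of another kind.

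Several questions are left open. Our proof does not cover symbols with a term in $k^2$, which are allowed in \cite{BKP}. We do not know whether the smooth geodesics with the truncated data $P_Nu_0$ converge to $\Phi_tu_0$, nor whether the homeomorphisms $\varphi_t$ are almost surely singular for $t\ne0$. Finally, the Weil--Petersson flow is ergodic in every genus \cite{BMW}. Theorems \ref{main} and \ref{limit} give a precise meaning to the question whether its limit, a Hamiltonian partial differential equation on the circle, is ergodic too.

\end{document}
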